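# Failure of quantum unique ergodicity in Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\sqrt6-\sqrt2<\gamma<2$, we prove that a $\gamma$-Liouville quantum gravity surface is almost surely not quantum uniquely ergodic: every point mass is a quantum limit. Polynomially many eigenfunctions with eigenvalue at most $\lambda$ are each localised in a disc of quantum area $\lambda^{-1+o(1)}$. In the same range we determine the growth exponent of the largest $L^p$ norm of the eigenfunctions, for every $p\ge 2$. For all $\gamma\in(0,2)$ we show that the largest supremum norm grows polynomially.

## 1. Introduction

Let $D\subset\mathbb C$ be a bounded domain. Let $h$ be the zero-boundary Gaussian free field (GFF) on $D$, with covariance $G_D(x,y)=-\log|x-y|+O(1)$. For $\gamma\in(0,2)$ put
$$\mu=\mu_h=\lim_{\delta\to0}\delta^{\gamma^2/2}e^{\gamma h_\delta(x)}dx,\qquad Q=\frac2\gamma+\frac\gamma2 .$$
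Liouville Brownian motion [4, 12] is Brownian motion time-changed by the additive functional with Revuz measure $\mu$. Up to a constant factor in the eigenvalues, its Dirichlet eigenpairs solve
$$-\Delta f_j=\lambda_jf_j\,\mu ,\qquad 0<\lambda_1\le\lambda_2\le\cdots,$$
where $(f_j)$ is a real orthonormal basis of $L^2(\mu)$.

### 1.1 The problem and earlier results

A surface is *quantum uniquely ergodic* (QUE), in the sense of Rudnick and Sarnak [17], if it has no exceptional eigenfunctions. Here this means that the whole sequence $f_j^2\mu$ converges weakly to $\mu/\mu(D)$. Berestycki and Wong [8] asked whether the eigenfunctions of Liouville quantum gravity (LQG) localise. They conjectured QUE, formulated with convergence in probability; see also [5, §4.5].

The best previous results are the following.

- The spectrum is discrete and the eigenfunctions are continuous [2, 16]. Heat kernel bounds of the type proved by Andres and Kajino [2] give $\|f_j\|_\infty\le\lambda_j^{1/2+o(1)}$.
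- Berestycki and Wong [8] proved a Weyl law and local heat trace asymptotics, which give equidistribution on average over $j$. Berestycki and Klein [6] studied the second-order term of the expected heat trace.
- Cai [9] proved that the spectrum is almost surely simple, so the measures $f_j^2\mu$ are canonical.
- Wong [19] proved that the spectrum is not discrete at $\gamma=2$.

To my knowledge, QUE had not been decided for any $\gamma$, and no polynomial lower bound on $\|f_j\|_\infty$ was known. Localised eigenfunctions do exist on symmetric, finitely ramified fractals [3], but LQG has neither property.

### 1.2 Results

Put $b_*=2/(Q^2-2)\in(0,1)$. The conditions $b_*>\frac12$, $Q^2<6$ and $\gamma>\sqrt6-\sqrt2\approx1.035$ are equivalent.

**Theorem 1.** *Let $\sqrt6-\sqrt2<\gamma<2$. Almost surely the following hold.*

*(a) For every $x\in\overline D$ there is a subsequence along which $f_j^2\mu\to\delta_x$ weakly. In particular, QUE fails.*

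*(b) For every $\theta<(6-Q^2)/4$ and $\eta>0$ there is $c>0$ with the following property. For every nonempty open $U\subset D$ and all large $\lambda$, at least $\lambda^\theta$ eigenfunctions with $\lambda_j\le\lambda$ satisfy*
$$\int_Bf_j^2\,d\mu\ge1-\lambda^{-c}\quad\text{for some disc }B\subset U\text{ with }\mu(B)\le\lambda^{-1+\eta}.$$

*(c) For every $p\in[2,\infty]$, we have $\max_{\lambda_j\le\lambda}\|f_j\|_{L^p(\mu)}=\lambda^{1/2-1/p+o(1)}$.*

The range includes $\gamma=\sqrt2$, $\sqrt{8/3}$ and $\sqrt3$. For pure gravity, $\gamma=\sqrt{8/3}$, the exponent in (b) is $11/24$. For comparison with (c), Hörmander's bound on a smooth compact surface is $\|f_j\|_\infty\le C\lambda_j^{1/4}$.

**Theorem 2.** *For every $\gamma\in(0,2)$, almost surely $\max_{\lambda_j\le\lambda}\|f_j\|_\infty\ge\lambda^{\min(1/2,\,b_*)-o(1)}$.*

Both theorems follow from one statement.

**Theorem 3.** *Let $\gamma\in(0,2)$, $0<b<b_*$ and $\eta>0$. Almost surely, for every nonempty open $U\subset D$ and all large $\lambda$, there are at least $\lambda^{1-b/b_*-\eta}$ disjoint discs $B\subset U$ such that $\mu(B)\le\lambda^{-1+\eta}$ and*
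$$\max_{\lambda_j\le\lambda}\int_Bf_j^2\,d\mu\ \ge\ \frac1{1+\lambda^{1-2b+\eta}}.$$

**Scope.** Theorem 1 settles the almost sure QUE question, negatively, in the stated range. The eigenfunctions we construct have density zero. They therefore do not refute convergence in probability for a deterministic index $j\to\infty$, which is the literal statement in [8]. They do show that the error probabilities there cannot be summable. We do not decide QUE for $\gamma\le\sqrt6-\sqrt2$, and we do not claim that this threshold is sharp.

### 1.3 Method

Our reduction to two atoms resembles an idea of Andres and Hartung [1], who time-change Brownian motion by the martingale measure of branching Brownian motion. They keep the Brownian motion fixed, collapse each subtree of the genealogy to an atom of the speed measure, and approximate the diffusion by the resulting walk on the leaves.

We apply our reduction at rare places where the cascade underlying $\mu$ has two heavy leaves at the end of a long light branch. Geometrically, these are two "baby universes" [14] behind a neck of conformal length $L$. The walk on the leaves has two states and one nonconstant mode. Tuning the ratio of the two masses makes this mode a pure dipole, which decays by a factor $e^{-L}$ along the neck. A similar cancellation produces the bound states of Friedrich and Wintgen [11].

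The exponents arise as follows. There are about $\lambda$ cells of quantum area $1/\lambda$. In each cell, the neck has $e^{2L}$ possible positions and costs probability $e^{-Q^2L/2}$, and the tuning costs $e^{-L}$. So a cell carries a quasimode of relative accuracy $\varepsilon=e^{-L}$ with probability about $\varepsilon^{1/b_*}$.

This never reaches the relative level spacing $1/\lambda$. We show, however, that $\varepsilon^2\ll1/\lambda$ already forces a localised eigenfunction. That step combines spectral averaging [10, 18] with the variation of eigenvalues in a parameter, as in Hassell's work on the stadium [13].

**Notation.** We write $B_r=B(0,r)$ and $\Gamma(x,y)=-\log|x-y|$. Constants $c,C$ may change from line to line. The constant implied in $O(\kappa)$ depends only on $\gamma$.

## 2. Preliminaries

### 2.1 Regular measures

Fix a small $\alpha=\alpha(\gamma)>0$. A measure $\nu$ with bounded support is *regular* if
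$$[\nu]:=\sup_{x,\,s>0}s^{-\alpha}\nu(B(x,s))<\infty .$$
By integration,
$$\nu(B(x,s))\le A(s/r)^\alpha\ \text{ for all }s\quad\Longrightarrow\quad\int\log_+^2\frac r{|x-y|}\,\nu(dy)\le\frac{2A}{\alpha^2}.\tag{2.1}$$
In particular, if $\nu$ is regular and $k\in L^2(\nu)$, the logarithmic potential of $k\nu$ is continuous.

For regular $\nu$ on $D$, the operator $\mathcal Gk=\frac1{2\pi}\int G_D(\cdot,y)k(y)\nu(dy)$ on $L^2(\nu)$ is Hilbert–Schmidt, positive and injective. Put $\mathcal L_\nu=\mathcal G^{-1}$. The pairs $(\lambda_j,f_j)$ are by definition the eigenpairs of $\mathcal L_\mu$; see [5, §2.3]. We use three elementary properties.

- If $u\in C_c(D)$ and $-\Delta u=k\nu$ with $k\in L^2(\nu)$, then $\mathcal L_\nu u=k$.
- For bounded $\phi$, we have $\mathcal L_{e^\phi\nu}=e^{-\phi}\mathcal L_\nu$, with the same domain.
- If $\nu'\le a\nu$, then $\lambda_j(\nu')\ge\lambda_j(\nu)/a$, by the min–max principle.

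The next bound is essentially known [2]. We include a short proof.

**Lemma 2.1.** *For regular $\nu$ on $D$ and $\lambda\ge2$, the eigenfunctions of $\mathcal L_\nu$ satisfy $\sup_x\sum_{\lambda_j\le\lambda}f_j(x)^2\le C_\nu\lambda\log\lambda$. Hence $\#\{j:\lambda_j\le\lambda\}\le C'_\nu\lambda\log\lambda$.*

*Proof.* Let $f$ be a unit vector in the span of these eigenfunctions, and let $k=\mathcal L_\nu f$. Then $\|k\|\le\lambda$ and $\langle k,\mathcal Gk\rangle\le\lambda$. Write $G_D/2\pi=\int_0^\infty p_t\,dt$, where $p_t$ is the Euclidean Dirichlet heat kernel, and split the integral at $\tau=\lambda^{-4/\alpha}$.

Both parts are positive semidefinite kernels. By Cauchy–Schwarz, the part $t>\tau$ contributes to $f(x)=\mathcal Gk(x)$ at most
$$\Big(\langle k,\mathcal Gk\rangle\int_\tau^\infty p_t(x,x)\,dt\Big)^{1/2}\le C(\lambda\log\lambda)^{1/2}.$$
Regularity gives $\|p_t(x,\cdot)\|_{L^2(\nu)}\le Ct^{-1+\alpha/4}$, so the part $t\le\tau$ contributes at most $C\lambda\tau^{\alpha/4}=C$. Maximising over $f$ gives the first claim. Integrating over $x$ gives the second. ∎

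### 2.2 The free field

We use the following standard facts; see [7, Chapters 1–3].

**(F1) Shifts and scaling.** The measure $\mu_h$ is a local function of $h$, and $\mu_{h+F}=e^{\gamma F}\mu_h$ for continuous $F$. Also $\mu_h(z+rA)=r^{\gamma Q}\mu_{h(z+r\cdot)}(A)$. Put $\|F\|_\nabla^2=\frac1{2\pi}\int|\nabla F|^2$. For $F\in H_0^1(D)$, the Cameron–Martin formula reads
$$\mathbb P(h\in\mathcal A)=\mathbb E\Big[\mathbf 1_{\mathcal A}(h+F)\,e^{-\langle h,F\rangle_\nabla-\|F\|_\nabla^2/2}\Big].\tag{2.2}$$
By Hölder's inequality, for $0<\kappa<1$,
$$\mathbb P(h\in\mathcal A)\le\mathbb P(h+F\in\mathcal A)^{1-\kappa}\,e^{\|F\|_\nabla^2/(2\kappa)}.\tag{2.3}$$

**(F2) Moments.** The measure $\mathbb E\mu$ has bounded density. There are $q>1$ and $\zeta>2$, depending on $\gamma$, such that $\mathbb E[\mu(B(x,s))^q]\le Cs^\zeta$ for $s\le1$. This holds up to the boundary, by conditional Jensen's inequality applied to the field on a larger domain. For small discs in a fixed compact subset of $D$, also $\mathbb E[\mu(B(x,s))^{-1}]\le Cs^{-C}$.

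Summing over dyadic grids gives $\mathbb E\big([\mu]^q\big)<\infty$ when $\alpha<(\zeta-2)/q$. It also gives $\mu(B(x,s))\ge c_0s^{a_0}$ for all discs in a fixed compact subset, with $a_0$ deterministic and $c_0>0$ random.

**(F3) Markov property.** In finitely many disjoint discs, $h$ is the sum of independent zero-boundary GFFs and an independent remainder that is harmonic in each disc.

Suppose $B(z,r)$ lies in a fixed compact subset of $D$, and let $\mathfrak h$ be the harmonic part there. Its covariance is $G_D-G_{B(z,r)}$. Consequently, uniformly in the disc:

- $\operatorname{Var}\mathfrak h(z)=\log(1/r)+O(1)$;
- $\operatorname{Cov}(\mathfrak h(x)-\mathfrak h(z),\mathfrak h(z))=O(1)$ for $x\in B(z,7r/8)$;
- $\sup_{B(z,7r/8)}|\mathfrak h-\mathfrak h(z)|$ has Gaussian tails.

Throughout, $H$ denotes a zero-boundary GFF on $B_8$, and $M=\mu_H$.

**Lemma 2.2.** *For each $\delta>0$ there is $c>0$ such that the following holds for large $L$, with $d=\delta L$. Each fixed disc $B=B(x,r)$ with $|x|\le1$ and $e^{-3L}\le r\le2$ satisfies, with probability at least $1-e^{-cL}$,*
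$$M(B)\ge e^{-d}r^{\gamma Q},\qquad M(B\cap B(y,s))\le e^dr^{\gamma Q}\min(1,s/r)^\alpha\quad\text{for all }y,s.\tag{2.4}$$

*Proof.* Apply (F3) in $B(x,2r)$ and rescale $B$ to $B_1$. Then $M|_B$ becomes $r^{\gamma Q}e^{\gamma\mathfrak h}M'$, where $M'$ has a fixed law. By (F2), both $[M']$ and $1/M'(B_1)$ are integrable. By (F3), $\mathbb P(\gamma\sup_B|\mathfrak h|>\delta L/2)\le Ce^{-cL}$. Markov's inequality finishes the proof. ∎

Next we count cells. Fix an open disc $U$ with $\overline U\subset D$. For $n\in\mathbb N$ put
$$r=e^{-n},\qquad\Lambda=e^{(2-\gamma^2/2)n},\qquad\mathcal Z_n=\{z\in r\mathbb Z^2:B(z,8r)\subset U\}.$$
For $z\in\mathcal Z_n$, write $h(z+r\,\cdot)=H_z+\mathfrak h_z$ on $B_8$, as in (F3). Call $z$ *good* if
$$|\mathfrak h_z(0)-\gamma n|\le n^{2/3}\quad\text{and}\quad o_z:=\sup_{B_7}|\mathfrak h_z-\mathfrak h_z(0)|\le n^{1/4}.$$
Uniformly over good $z$,
$$r^{\gamma Q}e^{\gamma\mathfrak h_z(0)}=\Lambda^{-1+o(1)}.\tag{2.5}$$

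**Lemma 2.3.** *Almost surely, $\mathcal Z_n$ contains at least $\Lambda^{1-o(1)}$ good points as $n\to\infty$.*

*Proof.* Let $S_z$ be the square of side $r$ centred at $z$. Then
$$\mu(S_z)\le r^{\gamma Q}e^{\gamma\mathfrak h_z(0)+\gamma o_z}Y_z,$$
where $Y_z=\mu_{H_z}(B_1)$ is independent of $\mathfrak h_z$ and has a fixed law with finite $q$th moment. Call $z$ *typical* if it is good and $Y_z\le e^{\sqrt n}$.

We have $r^{\gamma Q}\,\mathbb Ee^{\gamma\mathfrak h_z(0)}\le Cr^2$. Tilting the law by $e^{\gamma\mathfrak h_z(0)}$ shifts $\mathfrak h_z(0)$ by $\gamma n+O(1)$ and changes $o_z$ by $O(1)$. Hence
$$\mathbb E[\mu(S_z);\ z\text{ not typical}]\le Cr^2e^{-cn^{1/3}}.$$
This is summable over $z$ and $n$, so the total mass of the non-typical squares tends to zero almost surely. For large $n$ the squares cover a fixed disc, which has positive mass. Each typical square has mass at most $\Lambda^{-1+o(1)}$, and the claim follows. ∎

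## 3. From quasimodes to eigenfunctions

This section is deterministic. The important feature of the following bound is that it involves $N\varepsilon^2$ rather than $N\varepsilon$.

**Proposition 3.1.** *Let $\nu$ be regular on $D$, let $\psi:D\to[0,1]$ be Borel, and put $\nu_s=e^{s\psi}\nu$. Suppose that $E>0$, that $u,g$ are real, that $g=0$ on $\{\psi=0\}$, and that (with $0/0=0$)*
$$\mathcal L_\nu u=E(u+g),\qquad\int u^2d\nu=1,\qquad\int\Big(\psi u^2+\frac{g^2}\psi\Big)d\nu\le\varepsilon^2.$$
*Suppose that $\mathcal L_\nu$ has at most $N$ eigenvalues in $[0,10E]$. Let $K\ge1$ satisfy $K\varepsilon^2\le1/50$.*

*Then for all $s\in[\frac14,\frac34]$ outside a set of Lebesgue measure at most $C/K$, every orthonormal eigenbasis of $\mathcal L_{\nu_s}$ contains a function $f$ with eigenvalue at most $2E$ and*
$$\int_{\{\psi<1\}}f^2\,d\nu_s\ge\frac1{1+4K^2N\varepsilon^2}.$$
*The constant $C$ is absolute.*

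*Proof.* Put $\delta=K\varepsilon^2$ and $I=[Ee^{-\delta},Ee^\delta]$. Let $P_s$ be the spectral projection of $\mathcal L_{\nu_s}$ onto $I$, and let $\|\cdot\|_s$ be the norm of $L^2(\nu_s)$.

*Step 1: $u$ lies mostly in the range of $P_s$.* Let $\zeta=Ee^{i\delta}$. For complex $s$ in the half-disc $\{|s-\frac12|\le\frac12,\ \operatorname{Im}s\ge0\}$, define
$$A(s)=\mathcal L_\nu-\zeta e^{s\psi}\quad\text{on }L^2(\nu).$$
We have
$$\operatorname{Im}(\zeta e^{s\psi})=Ee^{\psi\operatorname{Re}s}\sin(\delta+\psi\operatorname{Im}s)\ge\tfrac E2(\delta+\psi\operatorname{Im}s).$$
Thus $A(s)$ and its adjoint are bounded below, and $A(s)^{-1}$ is holomorphic near the closed half-disc. If $f=A(s)^{-1}\sqrt\psi\,k$, then
$$\tfrac E2\operatorname{Im}s\,\|\sqrt\psi f\|_0^2\le|\langle A(s)f,f\rangle|\le\|k\|_0\,\|\sqrt\psi f\|_0 .$$
Therefore $\|\sqrt\psi A(s)^{-1}\sqrt\psi\|\le2/(E\operatorname{Im}s)$.

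Put $w_s=(\mathcal L_\nu-Ee^{s\psi})u=E\big(g+(1-e^{s\psi})u\big)$. Then $\|w_s/\sqrt\psi\|_0\le CE\varepsilon$. The function
$$\Phi(s)=E^{-1}\int w_s\,A(s)^{-1}w_s\,d\nu,$$
with no complex conjugation, is holomorphic and satisfies $|\Phi(s)|\le C\varepsilon^2/\operatorname{Im}s$. On the semicircle, $|s(1-s)|=\operatorname{Im}s$. Cauchy's theorem therefore gives
$$\Big|\int_0^1s(1-s)\Phi(s)\,ds\Big|\le C\varepsilon^2.$$

For real $s$, we have $A(s)=e^{s\psi}(\mathcal L_{\nu_s}-\zeta)$ and $w_s=e^{s\psi}(\mathcal L_{\nu_s}-E)u$. Let $a_j$ be the coefficients of $u$ in an orthonormal eigenbasis of $\mathcal L_{\nu_s}$, with eigenvalues $\lambda_j(s)$. Then
$$\operatorname{Im}\Phi(s)=\sin\delta\,\sum_ja_j^2\,\frac{(\lambda_j(s)-E)^2}{|\lambda_j(s)-\zeta|^2}.$$
For real $\lambda\notin I$, we have $|\lambda-E|\ge E\delta/2$, and hence $|\lambda-\zeta|\le3|\lambda-E|$. It follows that
$$\int_0^1s(1-s)\,\|(1-P_s)u\|_s^2\,ds\le C\varepsilon^2/\delta=C/K.\tag{3.1}$$

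*Step 2: spread-out eigenfunctions cross $I$ quickly.* The ordered eigenvalues $\lambda_j(s)$ are nonincreasing and Lipschitz on $[0,1]$. Since $\lambda_j(s)\ge\lambda_j(0)/e$, only those with $j\le N$ can enter $I$.

Apply analytic perturbation theory [15, Chapter VII] to the compact self-adjoint family $e^{s\psi/2}\mathcal Ge^{s\psi/2}$, whose eigenvalues are $1/\lambda_j(s)$. It gives the Hellmann–Feynman formula
$$\operatorname{tr}(P_s\psi)=-\sum_j\mathbf 1_I(\lambda_j(s))\,\frac d{ds}\log\lambda_j(s)\quad\text{for a.e. }s.$$
Each $j$ contributes at most $2\delta$ to the integral over $s$, so
$$\int_0^1\operatorname{tr}(P_s\psi)\,ds\le2\delta N.\tag{3.2}$$

*Step 3: conclusion.* By (3.1), (3.2) and Markov's inequality, outside a subset of $[\frac14,\frac34]$ of measure $C/K$ we have
$$\|(1-P_s)u\|_s\le\tfrac14,\qquad\operatorname{tr}(P_s\psi)\le T:=K^2N\varepsilon^2.$$
Fix such an $s$, and put $S=\{\psi<1\}$. We have $\|u\|_s\ge1$ and $\|u\mathbf 1_{S^c}\|_s^2\le e\varepsilon^2\le1/16$. Hence $\|P_s(u\mathbf 1_S)\|_s\ge\|u\|_s/2$.

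Let $p_1,\dots,p_J$ be the masses on $S$ of the basis eigenfunctions with eigenvalue in $I$. Cauchy–Schwarz gives $\|P_s(u\mathbf 1_S)\|_s^2\le\|u\|_s^2\sum p_i$, so $\sum p_i\ge1/4$. Also $\sum(1-p_i)\le T$. Therefore
$$\max_ip_i\ge\frac{\sum p_i}{\sum p_i+\sum(1-p_i)}\ge\frac1{1+4T}.\qquad∎$$

## 4. Two atoms behind a neck

This section is also deterministic. Let $U_+=\{\operatorname{Re}x>0\}$ and $U_-=\mathbb C\setminus U_+$. Put $\Pi(x,y)=1$ if $x$ and $y$ lie in the same one of these two sets, and $\Pi(x,y)=0$ otherwise.

In the next lemma, condition (i) says that the logarithmic kernel sees $\sigma$ as two atoms. Condition (ii) lets us adjust the mass of one of them. Condition (iii) says that the neck is light.

**Lemma 4.1.** *There are absolute constants $\eta_0,C>0$ with the following property. Let $R\ge3$ and $\ell\ge1$. Let $\sigma$ be a regular probability measure on $\overline B_R$, and let $\phi:\mathbb C\to[0,1]$ be Borel. Assume:*

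*(i) $\|\ell^{-1}\Gamma-\Pi\|_{L^2(\sigma\otimes\sigma)}\le\eta_0$;*

*(ii) $\sigma(U_+)=\frac12$ and $\|\phi-\mathbf 1_{U_+}\|_{L^2(\sigma)}\le\eta_0$;*

*(iii) $\sup_x\int_{|y|\ge1/2}\Theta(x,y)^2\,\sigma(dy)\le\eta_0$, where $\Theta(x,y)=\log R+\log_+\frac{|y|}{|x-y|}$.*

*Put $\sigma_t=e^{t\phi}\sigma$. Then for every $t$ in some subinterval of $[-1,1]$ of length $2/R$, there are $E\in[1/(C\ell),C/\ell]$ and a continuous function $v$ on $\mathbb C$ such that*
$$-\Delta v=Ev\sigma_t,\qquad\int v^2d\sigma_t=1,\qquad|v(x)|\le C\max\Big(\frac1{|x|},\frac1R\Big)\quad\text{for }|x|\ge1.$$

*Proof. Step 1: the two-state model.* Work in $L^2(\sigma)$, with $|t|\le1$. Let $\xi_t=e^{t\phi/2}$, and let $P_t$ be the orthogonal projection onto $\xi_t^\perp$. Let $A_t$ be the operator with kernel $\ell^{-1}\xi_t(x)\Gamma(x,y)\xi_t(y)$. These three objects are bounded and Lipschitz in $t$, with absolute constants.

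Replace $\phi$ by $\mathbf 1_{U_+}$ and $\ell^{-1}\Gamma$ by $\Pi$, and mark the resulting objects with a superscript $0$. By (i) and (ii), each changes by $O(\eta_0)$ in norm. Put $m_+=e^t/2$, $m_-=1/2$ and $e_\pm=\sqrt2\,\mathbf 1_{U_\pm}$. Then
$$\xi_t^0=\sqrt{m_+}\,e_++\sqrt{m_-}\,e_-,\qquad A_t^0=m_+\,e_+\otimes e_++m_-\,e_-\otimes e_- .$$
So $P_t^0A_t^0P_t^0$ has rank one. Its nonzero eigenvalue and a corresponding unit eigenvector are
$$\tau_t^0=\frac{2m_+m_-}{m_++m_-},\qquad y_t^0=\frac{\sqrt{m_-}\,e_+-\sqrt{m_+}\,e_-}{\sqrt{m_++m_-}}.$$
Moreover,
$$\langle\xi_t^0,A_t^0y_t^0\rangle=\sqrt{\frac{m_+m_-}{m_++m_-}}\,(m_+-m_-).\tag{4.1}$$

For small $\eta_0$, the top eigenvalue $\tau_t=\tau_t^0+O(\eta_0)$ of $P_tA_tP_t$ is therefore simple, with a uniform spectral gap. Both $\tau_t$ and its unit eigenvector $y_t=y_t^0+O(\eta_0)$ are Lipschitz in $t$, with absolute constants.

*Step 2: tuning.* Put
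$$v=y_t/\xi_t,\qquad c_t=-\frac{\langle\xi_t,A_ty_t\rangle}{\tau_t\|\xi_t\|^2}.$$
Then $\int v\,d\sigma_t=0$ and $\int v^2d\sigma_t=1$. The eigenvalue equation becomes
$$v(x)=c_t+\frac1{\ell\tau_t}\int\Gamma(x,y)v(y)\,\sigma_t(dy).\tag{4.2}$$
The right side defines a continuous version of $v$ on $\mathbb C$. It tends to $c_t$ at infinity, and it solves the required equation with $E=2\pi/(\ell\tau_t)$.

By (4.1), $c_{1/2}$ and $c_{-1/2}$ have opposite signs when $\eta_0$ is small. So the Lipschitz function $c_t$ vanishes at some $t_*\in(-\frac12,\frac12)$. For $|t-t_*|\le1/R$ we have $|c_t|\le C/R$. Fix such a $t$.

*Step 3: decay.* Let $\omega(x)=\max(1/|x|,1/R)$ and $W=\sup_{|x|\ge1}|v(x)|/\omega(x)$, which is finite. Since $v$ has mean zero, (4.2) gives
$$|v(x)|\le\frac CR+C\int k(x,y)|v(y)|\,\sigma(dy),\qquad k(x,y)=\Big|\log\frac{|x|}{|x-y|}\Big|.$$
Let $|x|\ge1$ and $|y|\le R$. If $|y|\le|x|/2$, then $k\le2|y|/|x|$. Otherwise $k\le C\Theta$. Since $\Theta\ge1$, in both cases $k\le C\Theta|y|/|x|$. For $|y|<1/2$ we also have $k\le1/|x|$.

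On $\{|y|<1\}$, use these bounds with Cauchy–Schwarz and (iii). On $\{1\le|y|\le R\}$, use $|y||v(y)|\le W$ and (iii). The result is
$$|v(x)|\le\frac CR+\frac{C+C\eta_0W}{|x|}.$$
Thus $W\le C+C\eta_0W$, which bounds $W$ when $\eta_0$ is small. ∎

Multiplying $v$ by a smooth cutoff creates an error that is singular with respect to the LQG measure. The next lemma repairs this.

**Lemma 4.2.** *Let $\mathbb A=\{2<|x|<5\}$. Let $\nu$ be a regular measure on $\mathbb A$ with $\nu(B(x,s))\ge c_0s^{a_0}$ whenever $B(x,s)\subset\mathbb A$. Let $v$ be continuous on $\mathbb C$, and harmonic with $|v|\le\rho$ on $\{|x|>1\}$.*

*Then there are a continuous function $u$ supported in $\overline B_5$ and a Borel function $k$ vanishing off $\mathbb A$ such that $u=v$ on $B_2$ and*
$$-\Delta u=k\nu,\qquad|u|+|k|\le C\rho\qquad\text{on }\{|x|>1\}.$$
*The constant $C$ depends only on $a_0$ and on upper bounds for $1/c_0$ and $[\nu]$.*

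*Proof.* We first show that every function $q$ harmonic near $\overline{\mathbb A}$ satisfies
$$\sup_{3\le|x|\le4}|q(x)|\le C\|q\|_{L^1(\nu)}.\tag{4.3}$$
Assume $q\not\equiv0$. Let $x_0\in\mathbb A$ maximise $\operatorname{dist}(x,\partial\mathbb A)^{a_0}|q(x)|$, and put $s=\operatorname{dist}(x_0,\partial\mathbb A)$. Then $|q|\le2^{a_0}|q(x_0)|$ on $B(x_0,s/2)$. The gradient estimate for harmonic functions gives $|q|\ge|q(x_0)|/2$ on $B(x_0,cs)$. Hence $\|q\|_{L^1(\nu)}\ge cs^{a_0}|q(x_0)|$, which implies (4.3).

Fix $\vartheta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Let $w=-\Delta(\vartheta v)$ on $\{|x|>1\}$, and $w=0$ elsewhere. Then $w$ is supported in $\{3\le|x|\le4\}$, and $|w|\le C\rho$. By (4.3) and the Hahn–Banach theorem, there is $k$ with $|k|\le C\rho$ such that
$$\int qk\,d\nu=\int qw\,dx\quad\text{for every }q\text{ harmonic near }\overline{\mathbb A}.$$
Put
$$V(x)=\frac1{2\pi}\int\Gamma(x,y)\big(k(y)\nu(dy)-w(y)\,dy\big).$$
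This function is continuous. Taking $q=\Gamma(x,\cdot)$ shows that it vanishes off $\overline{\mathbb A}$, and (2.1) gives $|V|\le C\rho$. Take $u=\vartheta v+V$. ∎

## 5. The probability of a resonator

From now on, fix
$$\psi(x)=\min\{1,(|x|-1)_+^{2/3}\},\qquad\chi=1-\psi .$$
The exponent $2/3$ ensures both that $\chi\in H_0^1(B_8)$ and that $1/\psi$ is Lebesgue integrable on $\{1<|x|<6\}$.

Call a measure $\nu$ an *$(E,\varepsilon)$-resonator* if there are $u\in C_c(B_6)$ and a bounded Borel function $g$ vanishing on $\overline B_1$ such that, on $B_6$,
$$-\Delta u=E(u+g)\nu,\qquad\int u^2d\nu=1,\qquad\int\Big(\psi u^2+\frac{g^2}\psi\Big)d\nu\le\varepsilon^2.$$
The events defined by this condition are projections of Borel sets, and so are universally measurable.

The notion has two stability properties. If $\nu$ is an $(E,\varepsilon)$-resonator, $a>0$ and $s\in\mathbb R$, then
$$a\nu\text{ is an }(E/a,\varepsilon)\text{-resonator},\qquad e^{s\psi}\nu\text{ is an }(E,e^{C(1+|s|)}\varepsilon)\text{-resonator}.\tag{5.1}$$
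For the second property, replace $g$ by $(u+g)e^{-s\psi}-u$, whose modulus is at most $e^{|s|}(|g|+|s|\psi|u|)$, and renormalise.

**Proposition 5.1.** *Fix $\kappa\in(0,\frac12)$. Let $\mathcal E_L$ be the event that $M(B_2)\le e^{2\kappa L}$ and that $M$ is an $(E,e^{-(1-\kappa)L})$-resonator for some $E\in(0,1]$. For all large $L$,*
$$\mathbb P(\mathcal E_L)\ge\exp\big(-(1/b_*+O(\kappa))L\big).$$

*Proof.* Put $\rho=e^{-L}$ and $\ell=\lceil\kappa L\rceil$. For $w\in B_{1/4}\cap3\rho\mathbb Z^2$, let
$$\mathcal E_{L,w}=\mathcal E_L\cap\{M(B(w,\rho))>\tfrac12M(\overline B_1)\}.$$
These events are disjoint, and there are at least $ce^{2L}$ of them. Since $1/b_*=Q^2/2-1$, it suffices to prove, uniformly in $w$, that
$$\mathbb P(\mathcal E_{L,w})\ge\exp\big(-(Q^2/2+1+O(\kappa))L\big).\tag{5.2}$$

*Step 1: the shift.* Put $w_\pm=w\pm\rho/4$ and
$$J_0(y)=\min\Big(L,\log_+\frac1{2|y-w|}\Big),\qquad J_\pm(y)=\min\Big(\ell,\log_+\frac\rho{8|y-w_\pm|}\Big).$$
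These functions vanish outside $B_{3/4}$, and $J_0=L$ on the supports of $J_\pm$. Their gradients have disjoint supports, with $\|J_0\|_\nabla^2=L$ and $\|J_\pm\|_\nabla^2=\ell$.

For $|t|\le\ell$, define
$$\phi=J_+/\ell,\qquad F_t=QJ_0+(Q+1/\gamma)(J_++J_-)+t\phi/\gamma,\qquad M^t=e^{\gamma F_t}M.$$
Then $\|F_t\|_\nabla^2=(Q^2+O(\kappa))L$.

Consider the discs
$$B(w,2e^{-k})\quad(0\le k\le\lceil L\rceil),\qquad B(w_\pm,\rho e^{-k}/8)\quad(0\le k\le\ell).$$
Let $\mathcal T$ be the event that:

- all these discs satisfy (2.4);
- $|\langle H,J_0\rangle_\nabla|\le d$ and $|\langle H,J_\pm\rangle_\nabla|\le d$;
- $\int_{1<|x|<6}\psi^{-1}dM\le C_0$, and $M|_{\mathbb A}$ satisfies the hypotheses of Lemma 4.2 with $1/c_0\le C_0$ and $[M|_{\mathbb A}]\le C_0$.

By (F2), the last condition has probability at least $3/4$ for a suitable constant $C_0$. By Lemma 2.2 and a union bound, there is a deterministic $d=d(L)$ with $L^{2/3}\le d=o(L)$ for which the first two conditions have probability tending to one, uniformly in $w$. Hence $\mathbb P(\mathcal T)\ge1/2$ for large $L$. In Steps 2–4 we work on $\mathcal T$.

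*Step 2: masses.* The discs above cut $\overline B_1$ into $O(L)$ pieces. Call a piece a *neck piece* if it lies outside both discs $B(w_\pm,\rho/8)$. The others are *leaf pieces*. The $k$th leaf piece about $w_\pm$ has outer radius $\rho e^{-k}/8$. It is an annulus for $k<\ell$ and a disc for $k=\ell$.

On a piece of outer radius $r$, the density $e^{\gamma F_t}$ is

- at most $Cr^{-\gamma Q}$ on a neck piece;
- comparable to $r^{-\gamma Q}e^k$ on the $k$th leaf piece about $w_-$;
- comparable to $r^{-\gamma Q}e^{k+tk/\ell}$ on the $k$th leaf piece about $w_+$.

Cut $\overline B_1$ along the vertical line through $w$, and let $|t|\le\ell/2$. By (2.4), the $M^t$-mass of the left part lies in $[ce^{\ell-d},Ce^{\ell+d}]$. That of the right part lies in $[ce^{\ell+t-d},Ce^{\ell+t+d}]$. By continuity, the two masses are equal at some $t_0$ with $|t_0|\le3d$. Put
$$m=M^{t_0}(\overline B_1)=e^{\ell+O(d)}.$$

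Let $\sigma$ be the image of $m^{-1}M^{t_0}|_{\overline B_1}$ under $y\mapsto(y-w)/\rho$. Transport $\phi$ by the same map, and put $R=2/\rho$. Let $\sigma'$ be the restriction of $\sigma$ to a piece whose outer radius in the new coordinates is $r'$. Then
$$\sigma'(B(x,s))\le A\min(1,s/r')^\alpha,\qquad A=\begin{cases}e^{-\ell+O(d)}&\text{for a neck piece},\\ e^{k-\ell+O(d)}&\text{for a }k\text{th leaf piece}.\end{cases}\tag{5.3}$$

*Step 3: the hypotheses of Lemma 4.1.* Only neck pieces meet $\{|y|\ge1/2\}$, and $|y|\le r'$ on each of them. By (5.3) and (2.1), the supremum in (iii) is at most $CL^3e^{-\ell+O(d)}=o(1)$.

Put $\beta=\eta_0/2$. Define the two *cores* as the unions of the leaf pieces with $k\ge(1-\beta)\ell$ about $w_+$ and about $w_-$. The complement of the cores has $\sigma$-mass at most $e^{-\beta\ell+O(d)}=o(1)$. On the cores, $|\phi-\mathbf 1_{U_+}|\le\beta$. Together with the choice of $t_0$, this gives (ii).

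For (i), let $\Gamma'=\min(\Gamma,(1+\beta)\ell)$. There are three kinds of pairs.

- For two points in the same core, $|\Gamma'/\ell-1|\le\beta$.
- For points in opposite cores, $\Gamma'/\ell=O(1/\ell)$.
- The remaining pairs have mass $o(1)$, and $|\Gamma'|/\ell\le C/\kappa$ on the support of $\sigma\otimes\sigma$.

Thus $\|\Gamma'/\ell-\Pi\|_{L^2(\sigma\otimes\sigma)}\le\beta+o(1)$. Summing (5.3) over the pieces gives $\sigma(B(x,s))\le e^{O(d)}(se^\ell)^\alpha$. So (2.1), with $r=e^{-(1+\beta)\ell}$, yields
$$\sup_x\int(\Gamma-\Gamma')^2\,\sigma(dy)\le e^{O(d)-\alpha\beta\ell}=o(1).$$
This proves (i) for large $L$.

*Step 4: the resonator.* Apply Lemma 4.1 and return to the original coordinates. For all $t$ in a subinterval of $[t_0-1,t_0+1]$ of length $\rho$, we obtain $v$ and $E\asymp1/(\ell m)$ with
$$-\Delta v=Ev\,M^t|_{\overline B_1},\qquad\int_{\overline B_1}v^2dM^t=m,\qquad|v|\le C\rho\ \text{ on }\{|x|>1\}.$$
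In particular, $E\le1$. Outside $B_1$ we have $M^t=M$. Let $u$ and $k$ be given by Lemma 4.2, and put $g=(k/E-u)\mathbf 1_{\{|x|>1\}}$. Then $-\Delta u=E(u+g)M^t$, and
$$\frac{\int(\psi u^2+g^2/\psi)\,dM^t}{\int u^2\,dM^t}\le\frac{C\rho^2}{E^2m}\le C\rho^2\ell^2m\le e^{-2(1-\kappa)L}.$$
Also $M^t(B_2)\le em+C_0\le e^{2\kappa L}$, and the cores lie in $B(w,\rho)$. Hence $H+F_t\in\mathcal E_{L,w}$ for all these $t$.

*Step 5: removing the shift.* Apply (2.2) with $F=F_t$, and average over $t\in[-\ell,\ell]$. On $\mathcal T$ we have $\langle H,F_t\rangle_\nabla=O(d)$. By Fubini's theorem,
$$\mathbb P(\mathcal E_{L,w})\ge\mathbb P(\mathcal T)\,\frac\rho{2\ell}\,\exp\big(-(Q^2/2+O(\kappa))L-O(d)\big).$$
This is (5.2). ∎

## 6. Proofs of the theorems

### Proof of Theorem 3

By countability, it suffices to treat one disc $U$ with $\overline U\subset D$. Use the notation of Lemma 2.3. Fix $\kappa>0$, small in terms of $\gamma,b,\eta$, and put
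$$L=b\log\Lambda,\qquad\varepsilon=\Lambda^{-b+2\kappa},\qquad K=\Lambda^\kappa,\qquad N=\Lambda^{1+2\kappa}.$$
Note that $K\varepsilon^2\to0$. Let $\mathcal N_n$ be the event that $\mathcal L_\mu$ has at most $N$ eigenvalues in $[0,30\Lambda^{1+\kappa}]$. By Lemma 2.1, almost surely $\mathcal N_n$ holds for all large $n$.

Split $\mathcal Z_n$ into $17^2$ classes, according to the coordinates of $z/r$ modulo $17$. Within a class, the discs $B(z,8r)$ are disjoint. Call a class *rich* if it has at least $\Lambda^{1-\kappa}$ good points. By Lemma 2.3, almost surely some class is rich for every large $n$.

Fix a class, and let $\mathcal F$ be generated by the remainder in (F3) for its discs. Goodness and richness are $\mathcal F$-measurable. The fields $H_z$ are independent copies of $H$, independent of $\mathcal F$. Below, $z$ ranges over the good points of the class.

*Step 1: many resonators.* Write $\psi_z(x)=\psi((x-z)/r)$ and $\chi_z=1-\psi_z$. Decompose $H_z$ orthogonally as
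$$H_z=H_z^\perp-\gamma^{-1}s_z\chi .$$
Here $s_z$ is a centred Gaussian variable of fixed positive variance, independent of $H_z^\perp$. The measure $\nu^z=e^{s_z\chi_z}\mu$ does not depend on $s_z$, and
$$\mu=e^{-s_z}\,e^{s_z\psi_z}\nu^z.\tag{6.1}$$

Let $\mathcal R_z$ be the event that:

- $\nu^z(B(z,2r))\le\Lambda^{-1+3\kappa}$;
- in the coordinates $(x-z)/r$, the measure $\nu^z$ is an $(E,\varepsilon)$-resonator for some $E\le\Lambda^{1+\kappa}$.

Given $\mathcal F$, this event depends only on $H_z^\perp$. We claim that
$$\mathbb P(\mathcal R_z\mid\mathcal F)\ge\Lambda^{-b/b_*-O(\kappa)}.\tag{6.2}$$

Multiply $\mathfrak h_z-\mathfrak h_z(0)$ by a fixed smooth cutoff that equals $1$ on $B_6$ and is supported in $B_{13/2}$. Call the result $F$. Interior estimates for harmonic functions give $\|F\|_\nabla\le Cn^{1/4}$. In the rescaled coordinates, $\mu$ equals $r^{\gamma Q}e^{\gamma\mathfrak h_z(0)}\mu_{H_z+F}$ on $B_6$.

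By Proposition 5.1 and (2.3),
$$\mathbb P(H_z+F\in\mathcal E_L\mid\mathcal F)\ge\Lambda^{-b/b_*-O(\kappa)}.$$
If this event holds and $|s_z|\le n^{2/3}$, then $\mathcal R_z$ holds for large $n$, by (2.5) and (5.1). The probability that $|s_z|>n^{2/3}$ is at most $Ce^{-cn^{4/3}}$, which is negligible. This proves (6.2).

Put
$$\mathcal A_z=\mathcal R_z\cap\{s_z\in[\tfrac14,\tfrac34]\},\qquad S=\sum_z\mathbb P(\mathcal A_z\mid\mathcal F).$$
Then $\mathbb P(\mathcal A_z\mid\mathcal F)=c\,\mathbb P(\mathcal R_z\mid\mathcal F)$ for a fixed $c>0$. If the class is rich,
$$S\ge\Lambda^{1-b/b_*-O(\kappa)},$$
which grows exponentially in $n$. The events $\mathcal A_z$ are conditionally independent, so Chebyshev's inequality gives
$$\mathbb P\Big(\sum_z\mathbf 1_{\mathcal A_z}<S/2\ \Big|\ \mathcal F\Big)\le4/S.\tag{6.3}$$

*Step 2: most resonators carry an eigenfunction.* Call $z$ *successful* if some $f_j$ with $\lambda_j\le6\Lambda^{1+\kappa}$ satisfies
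$$\int_{B(z,2r)}f_j^2\,d\mu\ge\frac1{1+4\Lambda^{1-2b+8\kappa}}.$$
Let $\mathcal B_z$ be the event that $\mathcal A_z\cap\mathcal N_n$ holds but $z$ is not successful.

On $\mathcal A_z$ we have $\mu\le\nu^z\le e\mu$. So on $\mathcal A_z\cap\mathcal N_n$, the operator $\mathcal L_{\nu^z}$ has at most $N$ eigenvalues in $[0,10\Lambda^{1+\kappa}]$. This property of $\nu^z$, like $\mathcal R_z$, does not involve $s_z$.

Condition on $\mathcal F$, on $H_z^\perp$, and on all $H_{z'}$ with $z'\ne z$ in the class. This fixes $\nu^z$ and leaves $s_z$ Gaussian. When $\mathcal R_z$ and the eigenvalue bound both hold, Proposition 3.1 applies to $\nu^z$ and $\psi_z$, with $K^2N\varepsilon^2=\Lambda^{1-2b+8\kappa}$.

By (6.1), the measures $\mu$ and $e^{s_z\psi_z}\nu^z$ have the same eigenfunctions up to normalisation. On $\mathcal A_z$, their eigenvalues differ by the factor $e^{s_z}\le3$. Since $s_z$ has bounded density,
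$$\mathbb P(\mathcal B_z\mid\mathcal F)\le\frac CK\,\mathbb P(\mathcal R_z\mid\mathcal F)\le\frac{C'}K\,\mathbb P(\mathcal A_z\mid\mathcal F).$$
For a rich class, Markov's inequality now gives
$$\mathbb P\Big(\sum_z\mathbf 1_{\mathcal B_z}>S/4\ \Big|\ \mathcal F\Big)\le C/K.\tag{6.4}$$

*Step 3: conclusion.* On the event that the class is rich, the bounds (6.3) and (6.4) are exponentially small in $n$. Apply the Borel–Cantelli lemma to all the classes. Almost surely, for all large $n$, some class contains at least $\Lambda^{1-b/b_*-O(\kappa)}$ successful points for which $\mathcal A_z$ holds. Their discs $B(z,2r)\subset U$ are disjoint, and each has $\mu$-mass at most $\Lambda^{-1+3\kappa}$.

Given a large $\lambda$, take the largest $n$ with $6\Lambda^{1+\kappa}\le\lambda$. Then $\Lambda\asymp\lambda^{1/(1+\kappa)}$, and the theorem follows because $\kappa$ is small in terms of $\eta$. ∎

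### Proof of Theorem 1

By countability, we may apply Theorem 3 simultaneously to all rational $b$ and $\eta$.

(b) We have $b_*>1/2$ and $1-1/(2b_*)=(6-Q^2)/4$. Choose $b\in(1/2,b_*)$ and $\eta'\in(0,\eta)$ such that
$$1-b/b_*-\eta'>\theta,\qquad c:=2b-1-\eta'>0.$$
Theorem 3 gives at least $\lambda^\theta$ disjoint discs, each carrying mass at least $1-\lambda^{-c}$ of some eigenfunction. This mass exceeds $1/2$ for large $\lambda$, so different discs give different eigenfunctions.

(a) Apply (b), with some $\theta>0$, to $U=D\cap B(x,1/k)$. There are infinitely many $j$ with $\int_Uf_j^2d\mu\ge1-1/k$. Choose one such index $j_k$ for each $k$, with $j_k$ increasing.

(c) For an eigenfunction as in (b), Hölder's inequality gives
$$\|f_j\|_p\ge\|f_j\mathbf 1_B\|_2\;\mu(B)^{1/p-1/2}\ge\tfrac12\lambda^{(1-\eta)(1/2-1/p)}.$$
Let $\eta\to0$. The matching upper bound follows from $\|f_j\|_p\le\|f_j\|_\infty^{1-2/p}$ and Lemma 2.1. ∎

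### Proof of Theorem 2

For a disc $B$ and an eigenfunction $f_j$ given by Theorem 3,
$$\|f_j\|_\infty^2\ge\frac1{\mu(B)}\int_Bf_j^2\,d\mu\ge\tfrac12\min\big(\lambda^{1-\eta},\lambda^{2b-2\eta}\big).$$
Let $b\uparrow b_*$ and $\eta\downarrow0$ along rational sequences. ∎
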